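\documentclass[11pt, letterpaper]{article}
\usepackage{fullpage,times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\tilde{O}}
\newcommand{\poly}{\mathop{\rm poly}}
\newcommand{\TCol}{\mbox{\sf Tri-Co}}
\newcommand{\ACPTC}{\mbox{\sf ACP-Tri-Co}}
\newcommand{\CountTC}{\mbox{\sf \#ACP-Tri-Co}}
\newcommand{\Prod}[1]{\mbox{\sf $#1$-Party-Product}}
\newcommand{\OV}{\mbox{\sf OV}}
\newcommand{\ACC}{\mathsf{ACC}^0}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\THR}{\mathsf{THR}}
\newcommand{\MAJ}{\mathsf{MAJ}}
\newcommand{\PTF}{\mathsf{PTF}}
\newcommand{\NEXP}{\mathsf{NEXP}}
\newcommand{\NTIME}{\mathsf{NTIME}}

\title{The Polynomial Method with Numbers on the Forehead:\\
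Faster Triangle Collection, and Lower Bounds for\\ Circuits with a Middle Layer of Threshold Gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Triangle Collection was designed to remain hard as long as any one of the main hypotheses of fine-grained complexity holds. Chan, Vassilevska Williams and Xu [STOC 2022] showed that the Orthogonal Vectors (OV) hypothesis alone forces $n^{3-o(1)}$ time, so its cubic barrier has outlived the recent refutations of the $3$SUM and APSP hypotheses. Unlike APSP and OV, the problem has also resisted the polynomial method. That method ends in a rectangular matrix product, and hence needs its input to split between two parties.

We extend the method to any constant number of number-on-forehead parties. Given $h$ arrays, each ignoring one of $h$ indices in $[N]$, we compute all $N^h$ generalized inner products of length $D$ in $\OO(N^hD^{\eps})$ time, for every $\eps>0$, when $D$ is a small enough power of $N$. The time drops to $\OO(N^h)$ when $\log D\le(\log N)^{1/h}$. This has two main consequences.
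\begin{itemize}
\item Triangle Collection and its all-color-pairs version can be solved deterministically in time $n^3/2^{\Omega((\log n/\log\log n)^{1/3})}$. Instances with $c\log n$ layers take truly subcubic time for every constant $c$.
\item $\NEXP$ does not have polynomial-size $\ACC\circ\THR\circ\AC$ circuits. In particular, it does not have constant-depth AND/OR circuits with one layer of polynomially many majority gates placed at any height. Williams's lower bound for $\ACC\circ\THR$ needs that layer to read the input variables directly.
\end{itemize}
We also decide satisfiability of $\ACC$ circuits over constant-degree polynomial threshold gates in $2^{n-n^{\eps}}$ time. All results are unconditional. We do not obtain a truly subcubic algorithm for unrestricted Triangle Collection, which would refute the OV hypothesis.
\end{abstract}

\section{Introduction}

Fine-grained complexity explains the running times of many problems by reductions from a few. To depend as little as possible on any single one of them, Abboud, Vassilevska Williams and Yu~\cite{AVY18} introduced \emph{Triangle Collection} (\TCol): given a graph with $n$ colored nodes, does every triple of colors appear on some triangle? They proved that it needs $n^{3-o(1)}$ time unless the $3$SUM hypothesis, the APSP hypothesis and the Strong Exponential Time Hypothesis all fail. Chan, Vassilevska Williams and Xu~\cite{CVX22} obtained the same bound from the Orthogonal Vectors hypothesis (OVH). For the all-color-pairs version \ACPTC, they also derived superquadratic bounds from the real-valued $3$SUM and APSP hypotheses.

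Much of this foundation gave way in 2026. Alman and Vassilevska Williams~\cite{AV26} refuted the $3$SUM and APSP hypotheses, for integers and for reals, and two preprints refute the Exponential Time Hypothesis~\cite{Cla26,Ope26}. OVH still stands, and with it the cubic lower bound for \TCol. On the algorithmic side, we know of no bound for \TCol\ better than $n^3/\poly\log n$.

This is in contrast with the problems from which its hardness was derived. The \emph{polynomial method} solves APSP in $n^3/2^{\Omega(\sqrt{\log n})}$ time~\cite{Wil18a}, and \OV\ in dimension $c\log n$ in $n^{2-1/O(\log c)}$ time~\cite{AWY15,CW21}. The same method gives the known lower bounds against $\ACC$~\cite{Wil14,Wil18b}. It has two steps. First, a group of tests is replaced by one polynomial with $D$ monomials. Second, the polynomial is evaluated on all pairs $(x_1,x_2)\in[N]^2$ in $\OO(N^2)$ time,\footnote{$\OO$ hides polylogarithmic factors, logarithms are in base $2$, and $[N]=\{0,\dots,N-1\}$.} by Coppersmith's rectangular matrix multiplication~\cite{Cop82}.

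The second step needs every monomial to be a function of $x_1$ times a function of $x_2$. A triangle test $A[i,j]\,B[j,k]\,C[i,k]$ does not have this form. It has the form studied in number-on-forehead communication~\cite{CFL83,BNS92}, where each factor sees all indices but one. So we ask:
\begin{center}
\emph{Does the polynomial method work with three or more number-on-forehead parties?}
\end{center}
We show that it does, for every constant number of parties.

\paragraph{Hypercliques.}
What is needed is a fast algorithm for the following problem. For $h=2$ it is the product of an $N\times D$ and a $D\times N$ matrix.

\begin{problem}[\Prod{h}]
Given arrays $F_1,\dots,F_h:[N]^h\times[D]\to\mathbb{Z}$ with $O(\log N)$-bit entries, where $F_i(x,z)$ does not depend on $x_i$, compute
\[ P(x)=\sum_{z\in[D]}\ \prod_{i=1}^h F_i(x,z)\qquad\text{for all }x\in[N]^h. \]
\end{problem}

For $h\ge3$, a polynomial improvement on the trivial time $N^hD$ was until recently ruled out by the Hyperclique hypothesis~\cite{LVW18}. Fischer~\cite{Fis26} has refuted that hypothesis, and his work is the closest to ours. Differentiating his circuit and applying it to cubes of side $D$ solves \Prod{h} in $N^hD^{1-\eps_h}$ time, for a small $\eps_h>0$. This does not suffice for the polynomial method. There, grouping $m$ tests saves a factor of $m$ but makes $D$ an unbounded power of $m$, so almost the whole factor $D$ has to disappear.

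\paragraph{Circuits with threshold gates.}
The two-party restriction also marks the edge of what is known in circuit complexity. Williams~\cite{Wil18b} proved that $\NEXP$ lacks small $\ACC$ circuits whose \emph{bottom} layer consists of linear threshold gates. His algorithm splits the weighted sum at each such gate into two halves. No such split exists once the gate reads ANDs of pairs of variables. To our knowledge, it was open whether $\NEXP$ has polynomial-size $\AC\circ\MAJ\circ\AC$ circuits. This class is the first level of the majority-depth hierarchy of Maciel and Th\'erien~\cite{MT98}. Earlier results that allow nonlinear functions below a threshold layer impose further restrictions, for example on the number of threshold gates or wires~\cite{HG91,RW93,LS11,ACW16,BKKLS19}.

\subsection{Our results}

\subsubsection{Main result: thin products of many arrays}

\begin{theorem}\label{thm:main}
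For every constant $h\ge2$ there is a constant $C_h$ such that the following holds. Let $1\le t\le\lambda$ be integers with $D\le2^\lambda$ and $\log N\ge C_h\,\lambda\,(\lambda/t)^{h-2}$. Then \Prod{h} can be solved deterministically in $(2\lambda/t)^{O(t)}\cdot\OO(N^h)$ time.
\end{theorem}

Taking $t=1$, or $t=\lceil\theta\lambda\rceil$ for a small constant $\theta$, gives the two forms in the abstract.

\begin{corollary}\label{cor:main}
Fix $h\ge2$. If $\log D\le(\log N)^{1/h}$, then \Prod{h} takes $\OO(N^h)$ time. For every $\eps>0$ there is an $\alpha>0$ such that it takes $\OO(N^hD^\eps)$ time whenever $D\le N^\alpha$.
\end{corollary}

The first bound matches the size of the output up to polylogarithmic factors.

\subsubsection{Triangle Collection}

Our algorithms count, for every pair of colors, the third colors that fail to complete it to a triangle. We call this problem \CountTC. It generalizes both \TCol\ and \ACPTC.

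\begin{theorem}\label{thm:tc}
\CountTC\ on $n$-node graphs can be solved deterministically in time
\[ n^3\big/2^{\Omega\left((\log n/\log\log n)^{1/3}\right)}. \]
\end{theorem}

An instance with $p$ \emph{layers} is a disjoint union of $p$ graphs, each with at most one node of each color. This is the problem {\sf Tri-Co**} of~\cite{CVX22}. Inclusion--exclusion solves it in $2^pn^{\omega+o(1)}$ time, which is subcubic for $p=c\log n$ only when $c$ is small.

\begin{theorem}\label{thm:layers}
\CountTC\ with $n$ colors and at most $c\log n$ layers can be solved deterministically in time $n^{3-\Omega(1/(\log^2c\,\log\log c))}$. This holds for all $4\le c\le2^{\eps_0(\log n/\log\log n)^{1/3}}$, where $\eps_0>0$ is an absolute constant.
\end{theorem}

The reduction in~\cite[Section~7]{CVX22} turns \OV\ with $n$ vectors of dimension $f$ into \TCol\ with $O(n^{2/3})$ colors and $f$ layers. Hence the saving in Theorem~\ref{thm:layers} must tend to zero with $c$ unless OVH fails, and a saving of $\omega(1/\log c)$ would improve the best known \OV\ algorithm.

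\subsubsection{Satisfiability and circuit lower bounds}

Let $\THR$ denote linear threshold gates with arbitrary weights, and $\PTF_k$ polynomial threshold gates of degree at most $k$. Layers are listed from the output to the inputs.

\begin{theorem}\label{thm:ptf}
For all constants $k,d,q$ there is an $\eps>0$ such that the satisfiability of $\ACC\circ\PTF_k$ circuits with $n$ inputs, depth $d$, modulus $q$ and size at most $2^{n^\eps}$ can be decided deterministically in $O(2^{n-n^\eps})$ time.
\end{theorem}

The case $k=1$ is due to Williams~\cite{Wil18b}. Reaching every constant $k$ matters because a random restriction turns an $\AC$ circuit into a polynomial of constant degree. This leads to our lower bound.

\begin{theorem}\label{thm:lb}
$\NEXP$ does not have polynomial-size $\ACC\circ\THR\circ\AC$ circuits. In particular, it does not have polynomial-size $\AC\circ\MAJ\circ\AC$ circuits.
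\end{theorem}

\begin{table}[ht]
\centering\small
\begin{tabular}{|c|c|c|c|}
\hline
Problem & Best previous result known to us & This paper & Reference\\
\hline
\Prod{h}, $D\le N^\alpha$ & $N^hD^{1-\eps_h}$, from~\cite{Fis26} & $\OO(N^hD^\eps)$ & Cor.~\ref{cor:main}\\
\hline
\TCol, \ACPTC & $n^3/\poly\log n$ & $n^3/2^{(\log n)^{1/3-o(1)}}$ & Thm.~\ref{thm:tc}\\
\hline
\TCol, $c\log n$ layers & truly subcubic for small $c$ & every constant $c$ & Thm.~\ref{thm:layers}\\
\hline
$\ACC\circ\PTF_k$ SAT in $2^{n-n^\eps}$ & $k=1$~\cite{Wil18b} & every constant $k$ & Thm.~\ref{thm:ptf}\\
\hline
Lower bound for $\NEXP$ & $\ACC\circ\THR$~\cite{Wil18b} & $\ACC\circ\THR\circ\AC$ & Thm.~\ref{thm:lb}\\
\hline
\end{tabular}
\caption{The results of this paper and their closest predecessors.}
\end{table}

\subsection{An Illustration of the Technique: Three Parties}\label{sec:three}

We now prove the case $h=3$ in full. It is all that Theorems~\ref{thm:tc} and~\ref{thm:layers} need.

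We start from Fischer's idea~\cite{Fis26}. Let $\tau$ exchange two digits of the index, and write the identity operator as $\tau+(I-\tau)$. The first term makes one way of pairing the arrays cheap, and the second term makes another way cheap. Fischer notes that the binary case of this identity also occurs in~\cite{Cla26}.

The new difficulty is that every term of such an expansion costs at least $N^h$, the size of the output. So there must be far fewer than $D$ terms, and yet each must save the entire factor $D$. We achieve this by stopping the expansion at two very unequal thresholds. On very long digits, a few factors $\tau$ already suffice, whereas the factors $I-\tau$ are needed in large number. In both cases, what remains can be done by thin matrix products.

\begin{fact}[\cite{Cop82}; see the exposition in~\cite{Wil18a}]\label{fact:thin}
Call the product of an $a\times d$ and a $d\times b$ matrix \emph{thin} if $d\le\min\{a,b\}^{1/10}$. A thin product of integer matrices with $w$-bit entries can be computed deterministically in $ab\cdot\poly(\log(ab),w)$ time.
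\end{fact}

The usual statement is for $a=b$ over a field. The form above follows by cutting into squares and by Chinese remaindering.

\begin{lemma}\label{lem:stop}
Let $t,\ell\ge1$, and let $\tau_1,\dots,\tau_{t+\ell-1}$ be commuting linear operators. Put $\tau_S=\prod_{p\in S}\tau_p$ and
\[ \Delta_R=\prod_{p\in R}(I-\tau_p)=\sum_{J\subseteq R}(-1)^{|J|}\tau_J. \]
Then $I=\sum\tau_S\Delta_R$, where the sum is over $\binom{t+\ell}{t}$ pairs $(S,R)$ of disjoint sets. Each pair is either a \emph{swap leaf}, with $|S|=t$ and $|R|<\ell$, or a \emph{difference leaf}, with $|R|=\ell$ and $|S|<t$.
\end{lemma}
\begin{proof}
Start with $S=R=\emptyset$. For $p=1,2,\dots$, split the current term using $I=\tau_p+(I-\tau_p)$, so that $p$ joins $S$ in one branch and $R$ in the other. Stop a branch as soon as $|S|=t$ or $|R|=\ell$. This takes at most $t+\ell-1$ steps. Each branch is a monotone lattice path that extends in exactly one way to a path from $(0,0)$ to $(t,\ell)$, and every such path arises once.
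\end{proof}

\begin{theorem}\label{thm:three}
Let $1\le t\le\lambda$ be integers, let $D\le2^\lambda$, and let $N$ be a power of two with $\log N\ge1400\lambda^2/t$. Then \Prod{3} can be solved in $\binom{10\lambda+t}{t}\cdot\OO(N^3)$ time.
\end{theorem}
\begin{proof}
Let $\ell=10\lambda$ and $\beta=\lceil110\lambda/t\rceil$. Cut the binary representations of $x_2$ and $x_3$ as
\[ x_2=(u_1,\dots,u_{t+\ell-1},\,x_2'),\qquad x_3=(w_1,\dots,w_{t+\ell-1},\,x_3'), \]
where each digit $u_p$ or $w_p$ has $\beta$ bits. The digits of one index use at most $11\lambda\cdot111\lambda/t$ bits, so $x_2'$ and $x_3'$ have at least $110\lambda$ bits each. Let $\tau_p$ exchange $u_p$ and $w_p$. It acts on arrays by $(\tau_pF)(x,z)=F(\tau_px,z)$. Applying Lemma~\ref{lem:stop} to the pointwise product $F_1F_2$ gives
\[ P=\sum_{(S,R)}P_{S,R},\qquad P_{S,R}(x)=\sum_z\big(\tau_S\Delta_R(F_1F_2)\big)(x,z)\cdot F_3(x,z). \]
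We compute each $P_{S,R}$ in $\OO(N^3)$ time.

\medskip\noindent\emph{Swap leaves.} We regroup the factors as
\[ P_{S,R}(x)=\sum_z\sum_{J\subseteq R}\Big[(-1)^{|J|}F_1(\tau_{S\cup J}x,z)\Big]\cdot\Big[F_2(\tau_{S\cup J}x,z)\,F_3(x,z)\Big]. \]
The first bracket does not depend on $x_1$. The second does not depend on $w_S=(w_p)_{p\in S}$. Indeed, $F_3$ ignores every $w_p$. The array $F_2$ ignores its slots for $u$, and these are the slots to which $\tau_{S\cup J}$ moves $w_S$.

Fix all coordinates of $x$ except $w_S$ and $x_1$. The formula is then a matrix product with rows indexed by $w_S$, columns by $x_1$, and inner index $(z,J)$. Both outer dimensions are at least $2^{110\lambda}$ and the inner dimension is at most $2^{11\lambda}$, so the product is thin. Its two input matrices are smaller than its output, and the outputs of all these products partition $[N]^3$.

\medskip\noindent\emph{Difference leaves.} Let $H=\tau_S\Delta_R(F_1F_2)$. For $p\in R$ we have $\tau_pH=-H$. So $H$ vanishes wherever $u_p=w_p$ for some $p\in R$. Call $x$ \emph{sorted} if $u_p<w_p$ for all $p\in R$. Every point not yet accounted for equals $\tau_Jx$ for a unique sorted $x$ and a unique $J\subseteq R$, and $H(\tau_Jx,z)=(-1)^{|J|}H(x,z)$.

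First we tabulate $H$ on the at most $N^3/2^\ell$ sorted points, using
\[ H(x,z)=\sum_{J\subseteq R}(-1)^{|J|}F_1(\tau_{S\cup J}x,z)\,F_2(\tau_{S\cup J}x,z). \]
Here $F_1$ ignores $x_1$ and $F_2$ ignores $x_2'$. With $z$ and all other coordinates fixed, this is a thin product with rows $x_2'$, columns $x_1$ and inner index $J$. The total time is $\OO(DN^3/2^\ell)\le\OO(N^3)$.

Second, for sorted $x$ and $J\subseteq R$,
\[ P_{S,R}(\tau_Jx)=(-1)^{|J|}\sum_zF_3(\tau_Jx,z)\,H(x,z). \]
The first factor does not depend on $x_3'$, and the second does not depend on $J$. With all coordinates of $x$ except $x_3'$ fixed, this is a product with rows $J$, columns $x_3'$ and inner index $z$. It is thin because $2^\ell\ge D^{10}$. These products have at most $N^3$ outputs in total.
\end{proof}

\subsection{Paper Organization}

Section~\ref{sec:prelim} collects definitions and the published results that we use. Section~\ref{sec:many} proves Theorem~\ref{thm:main}. Section~\ref{sec:tc} treats Triangle Collection, and Section~\ref{sec:circuits} treats circuits. These two sections are independent of each other. Section~\ref{sec:final} says what remains open.

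\section{Preliminaries}\label{sec:prelim}

Algorithms run on a word RAM. We assume throughout that $n$ and $N$ are sufficiently large.

\subsection{Triangle Collection and Variants}

We use the tripartite formulation, which is equivalent to the original one~\cite[Section~7]{CVX22}. The three parts of the graph use disjoint sets of colors. A triple $(i,j,k)$, with one color from each part, is \emph{covered} if some triangle has these colors.

\begin{problem}[\CountTC]
For every color $i$ of the first part and color $j$ of the second, count the colors $k$ of the third part for which $(i,j,k)$ is not covered.
\end{problem}

\TCol\ asks whether all the counts are zero, and \ACPTC\ asks which of them are. An instance with $n$ colors and $p$ layers is given by Boolean matrices $A_s,B_s,C_s$ for $s\in[p]$, each with at most $n$ rows and columns. The triple $(i,j,k)$ is covered if and only if $A_s[i,j]\,B_s[j,k]\,C_s[i,k]=1$ for some $s$.

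\begin{fact}[Small-bias sets~\cite{AGHP92}]\label{fact:bias}
Given $p$ and $0<\eta<1$, one can construct in $\poly(p/\eta)$ time a multiset $\Omega\subseteq\{0,1\}^p$ of size $O((p/\eta)^2)$ such that $\big|\sum_{r\in\Omega}(-1)^{\langle r,v\rangle}\big|\le\eta|\Omega|$ for every nonzero $v\in\{0,1\}^p$.
\end{fact}

\subsection{Circuits}

An $\AC$ circuit has constant depth and unbounded fan-in AND and OR gates, together with negations. An $\ACC$ circuit may also use MOD$_q$ gates for a constant $q$. A $\PTF_k$ gate outputs $1$ if and only if a given integer polynomial of degree at most $k$ in its inputs is nonnegative, and $\THR=\PTF_1$. The \emph{size} of a circuit is the length of its description, with coefficients in binary. A linear threshold function of $s$ inputs with real weights can be realized with integer weights of $O(s\log s)$ bits~\cite{MTT61}, so this convention does not weaken Theorem~\ref{thm:lb}.

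\begin{fact}[\cite{Yao90,BT94,AG94}; see {\cite[Lemma~4.1]{Wil14}}]\label{fact:bt}
For all $d,q$ there is an $f\ge1$ such that the following holds. An $\ACC$ circuit of depth $d$, modulus $q$ and size $s$ can be converted in $2^{O(\log^fs)}$ time into a list of at most $2^{O(\log^fs)}$ ANDs of its inputs, and a table that gives the output of the circuit from the number of these ANDs that are true.
\end{fact}

The \emph{canonical decision tree} of a DNF repeatedly takes the first term not yet falsified and queries its unset variables, until a term is satisfied or all are falsified. For constant $k$, its first $k+1$ levels can be built in polynomial time.

\begin{fact}[Switching lemma~\cite{Has86}, in the form of~\cite{Bea94}]\label{fact:switch}
Take a DNF of width at most $k$ on $n$ variables. Leave a uniformly random set of $pn$ variables free, where $p\le1/7$, and give uniformly random values to the others. The canonical decision tree of the restricted DNF has depth greater than $k$ with probability at most $(7pk)^k$.
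\end{fact}

\begin{fact}[Local reductions~\cite{JMV18}]\label{fact:local}
For every $L\in\NTIME(2^n)$ there are 3CNF formulas $\varphi_x$ such that $x\in L$ if and only if $\varphi_x$ is satisfiable, with the following property. Given $x$ of length $n$, one can construct in polynomial time a circuit with $n+O(\log n)$ inputs that maps the index of a clause of $\varphi_x$ to its three signs and its three $O(n)$-bit variable names. Each output of this circuit depends on $O(1)$ inputs.
\end{fact}

\begin{fact}[Easy witnesses~\cite{IKW02,Wil13}]\label{fact:ikw}
Suppose $\NEXP\subseteq\mathsf{P/poly}$. Then, for every exponential-time verifier of a language in $\NEXP$, every yes-instance has an accepted witness that is the truth table of a circuit of polynomial size.
\end{fact}

\section{Thin Products of Many Arrays}\label{sec:many}

We prove Theorem~\ref{thm:main} by removing one array at a time. As in Section~\ref{sec:three}, a difference leaf merges $F_1$ with $F_2$, and a swap leaf merges $F_2$ with $F_3$.

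Two things need care. A swap leaf creates a new summation index $J$. A difference leaf creates an array that ignores only a short index. We order the merges so that the new summation indices are only ever seen by the first two arrays, and so that the array with the short index always comes first. The index of the first array is never cut into digits.

\begin{problem}[Intermediate problem]\label{prob:aux}
Let $X=X_1\times\dots\times X_g$, where $g\ge2$ and each $X_i$ is the set of bit strings of some length. We are given integer arrays $F_1,F_2$ on $X\times Z\times Y$ and $F_3,\dots,F_g$ on $X\times Z$, where $F_i$ does not depend on $x_i$. Compute
\[ P(x)=\sum_{z\in Z}G(x,z)\prod_{i=3}^gF_i(x,z)\quad\text{for all }x\in X,\qquad\text{where}\quad G(x,z)=\sum_{y\in Y}F_1(x,z,y)\,F_2(x,z,y). \]
We call $g$ the \emph{order} of the instance.
\end{problem}

Fix $h$, $\lambda$ and $t$ as in Theorem~\ref{thm:main}. Define $\lambda_g=11^{g-2}\lambda$ and $b_2=10\lambda_h$. For $3\le g\le h$, define
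\[ \ell_g=10\lambda_{g-1},\qquad\beta_g=\lceil b_{g-1}/t\rceil,\qquad b_g=(t+\ell_g)\beta_g+b_{g-1}. \]
Note that $\lambda_g=\lambda_{g-1}+\ell_g$. An instance of order $g\le h$ is \emph{admissible} if $|Z|\le2^\lambda$ and there is an integer $m\ge0$ with $|Y|\le2^m$ such that
\begin{equation}\label{eq:adm}
m+\lambda_g\le\lambda_h,\qquad\log|X_1|\ge10(m+\lambda_g),\qquad\log|X_i|\ge b_g\ \text{ for }2\le i\le g.
\end{equation}
Since $b_g\ge b_2\ge10(m+\lambda_g)$, every $X_i$ then has at least $(|Y||Z|)^{10}$ elements. This has two consequences. Each input array of an admissible instance has at most $|X|$ entries. And an admissible instance of order $2$ is a thin product.

\begin{lemma}\label{lem:step}
An admissible instance of order $g\ge3$ reduces to admissible instances of order $g-1$ that have at most $\binom{t+\ell_g}{t}|X|$ outputs in total. The reduction takes $\binom{t+\ell_g}{t}\cdot\OO(|X|)$ time.
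\end{lemma}
\begin{proof}
Write $\ell=\ell_g$. Cut $t+\ell-1$ digits $u_p$ off $x_2$, and as many digits $w_p$ off $x_3$, each of $\beta_g$ bits. The remainders $x_2'$ and $x_3'$ have at least $b_{g-1}$ bits. Let $\tau_p$ exchange $u_p$ and $w_p$. By Lemma~\ref{lem:stop}, $P$ is the sum over all leaves of
\[ P_{S,R}(x)=\sum_z(\tau_S\Delta_RG)(x,z)\prod_{i=3}^gF_i(x,z). \]
It suffices to reduce each $P_{S,R}$, in $\OO(|X|)$ time, to admissible instances with at most $|X|$ outputs in total. Writing down these instances takes $\OO(|X|)$ time once their entries are available, because their arrays are no larger than their outputs.

\medskip\noindent\emph{Swap leaves.} Let $Y'=Y\times\{J:J\subseteq R\}$, and put
\begin{align*}
F_1'(x,z,(y,J))&=(-1)^{|J|}F_1(\tau_{S\cup J}x,z,y),\\
F_2'(x,z,(y,J))&=F_2(\tau_{S\cup J}x,z,y)\,F_3(x,z).
\end{align*}
Then $P_{S,R}=\sum_z\big(\sum_{Y'}F_1'F_2'\big)\prod_{i\ge4}F_i$. The array $F_1'$ ignores $x_1$. As in the proof of Theorem~\ref{thm:three}, $F_2'$ ignores $w_S$. So fixing all coordinates other than $(x_1,w_S,x_4,\dots,x_g)$ gives an instance of order $g-1$, and the outputs of these instances partition $X$.

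We check~\eqref{eq:adm} with $m'=m+\ell$. We have $m'+\lambda_{g-1}=m+\lambda_g$, so the first two conditions are unchanged. The new second index $w_S$ has $t\beta_g\ge b_{g-1}$ bits. The remaining indices have at least $b_g\ge b_{g-1}$ bits.

\medskip\noindent\emph{Difference leaves.} Let $H=\tau_S\Delta_RG$. As before, $H$ and $P_{S,R}$ vanish where $u_p=w_p$ for some $p\in R$, and $H(\tau_Jx,z)=(-1)^{|J|}H(x,z)$ for $J\subseteq R$. On the sorted points we tabulate
\[ H(x,z)=\sum_{y\in Y}\sum_{J\subseteq R}(-1)^{|J|}F_1(\tau_{S\cup J}x,z,y)\,F_2(\tau_{S\cup J}x,z,y). \]
With $z$ and all coordinates except $x_2'$ and $x_1$ fixed, this is a matrix product with inner dimension at most $2^{m+\ell}\le2^{m+\lambda_g}$. Both $x_1$ and $x_2'$ have at least $10(m+\lambda_g)$ bits, so the product is thin. The table takes $\OO(|Z||X|/2^\ell)\le\OO(|X|)$ time.

For sorted $x$ and $J\subseteq R$ we have
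\[ (-1)^{|J|}P_{S,R}(\tau_Jx)=\sum_zH(x,z)\,F_3(\tau_Jx,z)\prod_{i=4}^gF_i(\tau_Jx,z). \]
Fix $x_1$, $x_2'$, and values of the digits $u,w$ that are sorted on $R$. The right-hand side is then an instance of order $g-1$ with indices $(J,x_3',x_4,\dots,x_g)$ and $|Y|=1$. Indeed, $H$ ignores $J$, the second factor ignores $x_3'$, and $F_i$ ignores $x_i$. The outputs of these instances correspond to distinct points of $X$.

We check~\eqref{eq:adm} with $m'=0$. The first index $J$ has $\ell=10\lambda_{g-1}$ bits, and every other index has at least $b_{g-1}$ bits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Pad $N$ to a power of two. Since $t\le\lambda\le b_{g-1}$, we have $\beta_g\le2b_{g-1}/t$, and hence $b_g=O(\lambda/t)\cdot b_{g-1}$. So $b_h=O(\lambda(\lambda/t)^{h-2})$. For a suitable $C_h$, the input is therefore an admissible instance of order $h$ with $m=0$.

Apply Lemma~\ref{lem:step} until the order is $2$, and finish with Fact~\ref{fact:thin}. Each of the $h-2$ rounds at most doubles the bit length of the entries and adds $O(\lambda)$ to it, so all numbers have $O(\log N)$ bits. The total time is
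\[ \prod_{g=3}^h\binom{t+\ell_g}{t}\cdot\OO(N^h)=(2\lambda/t)^{O(t)}\cdot\OO(N^h).\qedhere \]
\end{proof}

\section{Triangle Collection}\label{sec:tc}

\subsection{Few Layers}

The first step is the deterministic polynomial method of Chan and Williams~\cite{CW21}, applied to groups of colors in the third part.

\begin{lemma}\label{lem:poly}
Let $m\ge2$. There is an integer $g$ with $\log m\le g=O(\log(mp))$ such that the following holds, where $D=m\sum_{a<g}\binom pa$. \CountTC\ with $n$ colors and $p$ layers reduces to a three-party product with index ranges $n$, $n$, $\lceil n/m\rceil$, inner dimension $D$, and $O(g)$-bit entries. The reduction takes $n^2\poly(D,p)$ time, plus $\poly(g)$ time per output of the product.
\end{lemma}
\begin{proof}
Take $\Omega$ from Fact~\ref{fact:bias} with $\eta=1/(4m)$, and let $g=\lceil\log(m|\Omega|)\rceil+2$. For a triple of colors, let $v(i,j,k)\in\{0,1\}^p$ have coordinates $v_s=A_s[i,j]\,B_s[j,k]\,C_s[i,k]$. The triple is uncovered exactly when $v=0$. Divide the colors of the third part into groups $K$ of size at most $m$, and put
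\[ E(i,j,K)=\sum_{k\in K}\sum_{r\in\Omega}(-1)^{\langle r,v(i,j,k)\rangle}. \]
An uncovered triple contributes $|\Omega|$. A covered one contributes at most $|\Omega|/(4m)$ in absolute value. So rounding $E/|\Omega|$ to the nearest integer gives the number of uncovered triples $(i,j,k)$ with $k\in K$. Since $|E|<2^{g-1}$, it suffices to know $E$ modulo $2^g$.

Identify $r$ with a subset of $[p]$. Then $(-1)^{\langle r,v\rangle}=\prod_{s\in r}(1-2v_s)$, and the terms of degree at least $g$ in this product are divisible by $2^g$. Let $e_T=(-2)^{|T|}\cdot|\{r\in\Omega:T\subseteq r\}|$. Let $A_T$ be the entrywise product of the $A_s$ with $s\in T$, and define $B_T$ and $C_T$ likewise. Then
\[ E(i,j,K)\equiv\sum_{|T|<g}\ \sum_{k\in K}B_T[j,k]\cdot C_T[i,k]\cdot e_TA_T[i,j]\pmod{2^g}. \]
Take as inner index the set $T$ together with the position of $k$ inside its group, using zeros for unused positions. The three factors ignore $i$, $j$ and $K$, respectively.
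\end{proof}

\begin{lemma}\label{lem:param}
There is an integer constant $\Gamma\ge2$ such that the following holds. Let $L=\log n$, and let $\kappa\ge\Gamma$ be an integer with $2\Gamma\kappa^3\log\kappa\le L$. Put $\mu=\lfloor L/(\Gamma\kappa^2\log\kappa)\rfloor$. Then \CountTC\ with $n$ colors and at most $2^\kappa L$ layers can be solved in $O(n^3/2^{\mu/2})$ time.
\end{lemma}
\begin{proof}
In this proof the constants hidden by $O(\cdot)$ do not depend on $\Gamma$. The assumptions give $\mu\ge\kappa$. They also give $\kappa\le L^{1/3}$, and hence $\mu/\log L\to\infty$. Add empty layers so that $p=2^\kappa\lceil L\rceil$, and apply Lemma~\ref{lem:poly} with $m=2^\mu$.

We have $\log p\le2\mu$, so $\mu\le g=O(\mu)$. In particular $g\le p$ when $\Gamma$ is large. As $\Gamma\le\kappa$, we get $p/g\le2^\kappa\cdot O(\Gamma\kappa^2\log\kappa)=2^{O(\kappa)}$. Hence
\[ D\le m\,(ep/g)^g\le2^\lambda,\qquad\text{where }\lambda=C\mu\kappa\text{ for an absolute integer constant }C. \]
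Note that $\lambda=O(L/\Gamma)$.

Let $N$ be the largest power of two that is at most $n/m$, so that $\log N\ge L/2$. Cover the outputs by $O(n^3/(mN^3))$ cubes of side $N$. Apply Theorem~\ref{thm:three} to each cube with $t=\lceil2800\lambda^2/L\rceil$. This $t$ satisfies $\log N\ge1400\lambda^2/t$, and $t\le\lambda$ when $\Gamma$ is large. Moreover $\lambda/t\le L/\lambda\le\kappa^{O(1)}$. Therefore
\[ \log\binom{10\lambda+t}{t}=O(t\log\kappa)=O\Big(\log\kappa+\frac{\mu^2\kappa^2\log\kappa}{L}\Big)=O\Big(\log\kappa+\frac\mu\Gamma\Big). \]
This is at most $\mu/4$ when $\Gamma$ is large. The total time is $\OO(n^3/2^{3\mu/4})+n^22^{O(\lambda)}=O(n^3/2^{\mu/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:layers}]
Apply Lemma~\ref{lem:param} with $\kappa=\max\{\lceil\log c\rceil,\Gamma\}$. Its hypothesis holds if $\eps_0$ is small enough.
\end{proof}

\subsection{The General Case}

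We separate colors by their number of nodes, as in~\cite[Section~7]{CVX22}.

\begin{proof}[Proof of Theorem~\ref{thm:tc}]
Let $L=\log n$, $\kappa=\lfloor(L/(2\Gamma\log L))^{1/3}\rfloor$ and $Q=2^{\lfloor\kappa/3\rfloor}$. Call a color \emph{heavy} if it has more than $Q$ nodes, and \emph{light} otherwise.

Consider a heavy color with $n'$ nodes. One $n\times n'\times n$ matrix product finds all pairs of nodes that have a common neighbor of this color. By Fact~\ref{fact:thin} it takes $\OO(n^2\lceil n'/n^{1/10}\rceil)$ time. In $O(n^2)$ further time we learn which triples containing this color are covered. We charge each triple to its first heavy color, and update the counts accordingly. There are at most $n/Q$ heavy colors, so all this takes $\OO(n^3/Q+n^{2.9})$ time.

For triples of light colors, create one layer for each $(a_1,a_2,a_3)\in[Q]^3$. This layer is the subgraph induced by the $a_1$-th node of each light color in the first part, the $a_2$-th in the second, and the $a_3$-th in the third, where these nodes exist. A light triple is covered in the graph if and only if it is covered in some layer. There are $Q^3\le2^\kappa$ layers, so Lemma~\ref{lem:param} applies. Since $\mu\ge\kappa$, it takes $O(n^3/2^{\kappa/2})$ time. The total is $n^3/2^{\Omega(\kappa)}$.
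\end{proof}

\section{Circuits with a Middle Layer of Threshold Gates}\label{sec:circuits}

\subsection{Satisfiability over Polynomial Threshold Gates}

We follow the plan of Williams's $\ACC$ algorithm~\cite{Wil14,Wil18b}, with Corollary~\ref{cor:main} in place of matrix multiplication. Splitting a polynomial of degree $k$ among $k+1$ parties is an idea of H{\aa}stad and Goldmann~\cite{HG91}.

\begin{proof}[Proof of Theorem~\ref{thm:ptf}]
Let $h=k+1$, and choose an integer $\mu\in[2n^\eps,2n^\eps+h]$ such that $h$ divides $n-\mu$. Let $C'$ be the OR of the $2^\mu$ circuits obtained by fixing the first $\mu$ variables in all possible ways. It is satisfiable if and only if the given circuit is, and it has size $2^{O(n^\eps)}$. Split its variables into $h$ equal blocks $x_1,\dots,x_h$, each ranging over $N=2^{(n-\mu)/h}$ values. Call a Boolean function a \emph{cylinder} if it ignores one of the blocks.

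A monomial of degree at most $k$ avoids at least one block. So the polynomial at each threshold gate can be written as $P_1+\dots+P_h$, where $P_i$ ignores $x_i$. Every bit of the two's complement representation of $P_i(x)$ is a cylinder, and it can be evaluated in $2^{O(n^\eps)}$ time. The sign of a sum of $h$ integers is computed from their bits by an $\AC$ circuit of polynomial size. Thus $C'$ is an $\ACC$ circuit of size $2^{O(n^\eps)}$ whose inputs are cylinders. Its depth is bounded in terms of $d$ and $k$.

Apply Fact~\ref{fact:bt} to this circuit, treating the cylinders as its inputs. We obtain $D=2^{O(n^{\eps f})}$ ANDs of cylinders, where $f$ depends only on $d,k,q$. Assign each cylinder to one block that it ignores. For $z\in[D]$, let $F_i(x,z)$ be the product of the cylinders in the $z$-th AND that are assigned to block $i$. The number of true ANDs on input $x$ is then
\[ \sum_{z\in[D]}\prod_{i=1}^hF_i(x,z). \]

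Choose $\eps=1/(2fh)$. The arrays can be tabulated in $N^{h-1}2^{O(n^{\eps f})}\le N^h$ time, and $\log D\le(\log N)^{1/h}$. By Corollary~\ref{cor:main}, we obtain the number of true ANDs for every $x$ in $N^h\poly(n)$ time. One table lookup per input gives the truth table of $C'$. The total time is $2^{n-\mu}\poly(n)=O(2^{n-n^\eps})$.
\end{proof}

\subsection{Removing the Bottom Layers}

\begin{lemma}\label{lem:sat}
For all constants $a,c,d,q$, the satisfiability of $\ACC\circ\THR\circ\AC$ circuits with $n$ inputs, size at most $n^a$, depth $d$ and modulus $q$ can be decided by a zero-error algorithm in expected time $O(2^n/n^c)$.
\end{lemma}
\begin{proof}
In the bottom $\AC$ part, push all negations to the inputs. This at most doubles the number of gates. Let $k$ be a large constant, chosen below. Let $V_0$ be the set of all variables. For $j=1,\dots,d$, choose a uniformly random subset $V_j\subseteq V_{j-1}$ of size $\lceil n^{1-j/(2d)}\rceil$. These sets are the only random choices of the algorithm. Put $n'=|V_d|=\lceil\sqrt n\rceil$.

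Enumerate all assignments $\rho$ to $V_0\setminus V_d$. For each one, process the bottom part in $d$ rounds, and reveal the values of $\rho$ on $V_{j-1}\setminus V_j$ in round $j$. We maintain that after round $j$, every gate of height at most $j$ has an explicit decision tree of depth at most $k$ over $V_j$. This holds for the input literals when $j=0$.

In round $j$, a gate of height $j$ is an OR or an AND of such trees over $V_{j-1}$. So the gate or its negation is an explicit DNF of width $k$. Restrict this DNF and build its canonical decision tree. If that tree has depth greater than $k$, declare $\rho$ \emph{bad} and stop. The trees of lower gates are simply restricted. All of this takes polynomial time.

For uniformly random $\rho$, and conditioned on the earlier rounds, round $j$ applies the distribution of Fact~\ref{fact:switch} with $p\le2n^{-1/(2d)}$. So the expected fraction of bad assignments is at most
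\[ 2n^a\big(14k\,n^{-1/(2d)}\big)^k. \]

For bad $\rho$, we try all $2^{n'}$ assignments to $V_d$. This takes $2^{n'}n^{O(a)}$ time, where the exponent $O(a)$ does not depend on $k$. So we can choose $k$ to make the expected total time for bad assignments $O(2^n/n^c)$.

For any other $\rho$, every input of a threshold gate is a decision tree of depth at most $k$. Summing over its accepting leaves writes it as an integer polynomial of degree at most $k$. The restricted circuit is therefore an $\ACC\circ\PTF_k$ circuit of size $\poly(n)$ on $n'$ variables. Theorem~\ref{thm:ptf} decides it in $O(2^{n'-(n')^\eps})$ time. Over all such $\rho$, this adds up to $2^{n-n^{\Omega(1)}}$.
\end{proof}

\subsection{The Lower Bound}

The last step is Williams's passage from algorithms to lower bounds~\cite{Wil13,Wil14}. We include it to confirm that it stays within our class.

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
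Suppose that every language in $\NEXP$ has polynomial-size $\ACC\circ\THR\circ\AC$ circuits. Then $\NEXP\subseteq\mathsf{P/poly}$. By the nondeterministic time hierarchy~\cite{Zak83}, there is a language $L\in\NTIME(2^n)\setminus\NTIME(2^n/n)$. Let $\varphi_x$ be as in Fact~\ref{fact:local}.

If $x\in L$, then by Fact~\ref{fact:ikw} some circuit $W$ of polynomial size maps variable names to values that satisfy $\varphi_x$. Circuit evaluation is in $\mathsf P$, so by assumption it has polynomial-size $\ACC\circ\THR\circ\AC$ circuits of a fixed depth and modulus. Hard-wiring the description of $W$ gives a circuit $W'$ in this class that is equivalent to $W$. The depth, modulus and polynomial size bound of $W'$ do not depend on $x$.

We now decide $L$ nondeterministically. Guess a circuit $W'$ within these bounds. Build a circuit $E$ that takes the index of a clause and outputs $1$ if and only if $W'$ violates that clause. It consists of the circuit from Fact~\ref{fact:local}, three copies of $W'$, and $O(1)$ gates that compare their outputs with the three signs. The circuit from Fact~\ref{fact:local} becomes part of the bottom $\AC$ layers, and each sign passes through a threshold gate of fan-in one. So $E$ is a polynomial-size $\ACC\circ\THR\circ\AC$ circuit with $n+O(\log n)$ inputs. It is unsatisfiable if and only if $W'$ satisfies $\varphi_x$.

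Guess the random choices in Lemma~\ref{lem:sat}, and run that algorithm on $E$ for at most its expected time bound. Accept if it reports that $E$ is unsatisfiable. The algorithm never errs, and some choice finishes within the bound. So we accept exactly the strings in $L$.

The $O(\log n)$ extra inputs cost a factor of $n^{O(1)}$. So does simulating a nondeterministic RAM on a nondeterministic Turing machine~\cite{GS89}. Taking $c$ large enough in Lemma~\ref{lem:sat} puts $L$ in $\NTIME(2^n/n)$, a contradiction.
\end{proof}

\section{Miscellaneous Remarks}\label{sec:final}

The central question left by~\cite{CVX22} is now whether Triangle Collection really needs $n^{3-o(1)}$ time. We have not settled it, and our results do not improve any algorithm for \OV. They show that the third party in \TCol\ is not an obstacle to the polynomial method, so that the saving for \TCol\ is within roughly a square of the best saving known for \OV.

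That square comes from the number of leaves in Lemma~\ref{lem:stop}. For $h=2$, Coppersmith's algorithm has only polylogarithmic overhead for all $D\le N^{1/10}$. We do not know whether \Prod{3} can be solved in $\OO(N^3)$ time for $D=N^\alpha$ with a fixed $\alpha>0$. If it can, then Lemma~\ref{lem:poly} would match the saving $1/O(\log c)$ of \OV.

Theorem~\ref{thm:lb} does not allow MOD gates \emph{below} the threshold layer, because Lemma~\ref{lem:sat} relies on the switching lemma. Replacing such gates by polynomials leads to polylogarithmic degree, and so to polylogarithmically many parties. Our constant $C_h$ grows too fast for that. A version of Theorem~\ref{thm:main} with polynomial dependence on $h$ would be a natural step toward lower bounds for $\ACC\circ\THR\circ\ACC$.

\end{document}
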